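# The 2-parity conjecture for (2,…,2)-isogenies and the parity of ranks of semistable abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Docking expressed the parity of the $2^\infty$-Selmer rank attached to an étale double cover of a curve of genus 2 or 3 as a sum of local terms, and conjectured that the result agrees with the root number. We prove a local formula in every genus, and more generally for every abelian variety with a polarisation of odd degree and a Galois-stable maximal isotropic subgroup of its 2-torsion. Our local terms equal the local root numbers at all archimedean and semistable places, including those above 2. Consequently, finiteness of Tate–Shafarevich groups implies the parity conjecture for all semistable principally polarised abelian varieties over number fields.

## 1. Introduction

Let $A$ be an abelian variety over a number field $K$, with $2^\infty$-Selmer rank $\operatorname{rk}_2A$ and root number $w(A)=\prod_v w(A/K_v)$. The *parity conjecture* says that $(-1)^{\operatorname{rk}A}=w(A)$. The *2-parity conjecture* says that $(-1)^{\operatorname{rk}_2A}=w(A)$.

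### Previous results

Let $D\to C$ be an étale double cover with Prym variety $P$. For $C$ of genus 2 or 3, Docking [Do] writes $\operatorname{rk}_2\operatorname{Jac}C+\operatorname{rk}_2P$ modulo 2 as a sum of local terms. The genus is restricted because the Poonen–Stoll local criterion [PS] for the order of Ш modulo squares applies only to Jacobians. He conjectures that his formula gives the root number [Do, Conj. 1.4]. Assuming this and finiteness of Ш, he deduces the parity conjecture for semistable curves of genus 2, and of genus 3 with a rational point.

Local formulae are also known for (2,…,2)-isogenies between Jacobians [DM] and for isogenies coming from Brauer relations [DGKM, Ko]. Assuming finiteness of Ш, [DGKM] gives a local formula for the rank parity of any Jacobian, but leaves open its comparison with root numbers.

The best comparisons with root numbers over general number fields that I know of are the following.

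- T. and V. Dokchitser prove the 2-parity conjecture for elliptic curves with a 2-isogeny, and the parity conjecture for elliptic curves assuming finiteness of Ш [DD].
- Green and Maistret treat products of two elliptic curves with isomorphic 2-torsion [GM].
- Coates, Fukaya, Kato and Sujatha treat $(p,\dots,p)$-isogenies for **odd** $p$, under conditions above $p$ [CFKS].
- Dokchitser and Maistret treat semistable principally polarised **surfaces**, requiring in the case of Jacobians that the curve has **good ordinary** reduction above 2 [DM]. They prove the 2-parity conjecture when $K(A[2])/K$ is a 2-extension, and the parity conjecture assuming finiteness of Ш.
- Morgan proves the 2-parity conjecture for hyperelliptic Jacobians over quadratic extensions of their field of definition, under reduction hypotheses [Mo].

### New results

A *triple* $(A,\lambda,W)$ consists of an abelian variety of dimension $g$ in characteristic 0, a polarisation of odd degree, and a Galois-stable maximal isotropic subgroup $W\subset A[2]$. Let $\phi:A\to A'=A/W$ be the quotient map, and define $\phi':A'\to A$ by $\phi'\phi=2$. Then $A'$ has a polarisation $\lambda'$ of odd degree with $\phi^*\lambda'=2\lambda$.

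Write $\ell(M)=\log_2|M|$ for a finite 2-group $M$, and $i(f)=\ell(\operatorname{coker}f)-\ell(\ker f)$ for a homomorphism $f$. For a triple over a local field $k$ put
$$j=i\big(\phi:A(k)\to A'(k)\big).$$
In §§2–3 we define a second local term $e\in\mathbb F_2$, as the invariant of an explicit 2-cocycle. Let $\text{Ш}_{\rm nd}$ be the quotient of $\text{Ш}[2^\infty]$ by its maximal divisible subgroup. Congruences are modulo 2 unless stated otherwise.

**Theorem A.** *For every triple over a number field, almost all $j_v$ and $e_v$ vanish, and*
$$\operatorname{rk}_2A\equiv\sum_v(j_v+e_v),\qquad \ell(\text{Ш}_{\rm nd}(A))+\ell(\text{Ш}_{\rm nd}(A'))\equiv\sum_v e_v .$$

The Prym isogeny $\operatorname{Jac}C\times P\to\operatorname{Jac}D$ comes from a triple in every genus. So Theorem A removes the genus restriction from Docking's theorem. With [PS], it also gives a local criterion for these Prym varieties:
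$$\ell(\text{Ш}_{\rm nd}(P))\equiv\sum_ve_v+\#\{v: C\text{ is deficient at }v\}+\#\{v: D\text{ is deficient at }v\}.$$

Call $A/k$ *admissible* if one of the following holds:

- $k$ is archimedean;
- $A$ is semistable, or is a quadratic twist of a semistable variety;
- the residue characteristic is odd and $A$ becomes semistable over a quadratic extension.

**Theorem B.** *For a triple over a local field $k$ with $A$ admissible, $w(A/k)=(-1)^{j+e}$.*

**Theorem C.** *Let $A/K$ be admissible at every place, for example semistable. The 2-parity conjecture holds for $A$ in each of the following cases.*

1. *$A$ is part of a triple.*
2. *$A=\operatorname{Jac}D$ for an étale double cover $D\to C$ of any genus. In particular, Docking's conjecture holds whenever $\operatorname{Jac}D$ is everywhere admissible.*
3. *$[K(A[2]):K]$ is a power of 2. No hypothesis on polarisations is needed.*

*Moreover, a semistable abelian variety over $K$ with a polarisation of odd degree satisfies the 2-parity conjecture over every quadratic extension of $K$ that is unramified above 2.*

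**Theorem D.** *Let $A/K$ be a semistable principally polarised abelian variety of any dimension. If $\text{Ш}(A/K(A[2]))[p^\infty]$ is finite for all primes $p$ dividing $2[K(A[2]):K]$, then $(-1)^{\operatorname{rk}A}=w(A)$.*

Theorems A–C are unconditional. I do not prove Theorem B, or Docking's conjecture, for the remaining additive reduction types.

Throughout, cochains are continuous and inhomogeneous, with coboundary $\partial$. We identify $\mathbb F_2$, $\mu_2$ and $\frac12\mathbb Z/\mathbb Z$.

## 2. A universal cohomology class

### Pairs and frames

Let $G$ be a profinite group with a character $\chi:G\to\mathbb Z_2^\times$, which in applications is the cyclotomic character. Let $V$ be a $2g$-dimensional $\mathbb Q_2$-representation with an equivariant symplectic form $\langle\,,\rangle:V\times V\to\mathbb Q_2(\chi)$.

A *pair* $\mathbf T=(T,T')$ in $V$ consists of stable lattices $2T\subset T'\subset T$, with $T$ self-dual for $\langle\,,\rangle$ and $T'$ self-dual for $\frac12\langle\,,\rangle$. The modules $W=T'/2T$ and $W'=T/T'$ are dual to each other. Also $\mathbf T^\dagger=(T',2T)$ is a pair for $\frac12\langle\,,\rangle$. "By symmetry" will mean "by the same argument applied to $\mathbf T^\dagger$".

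A triple gives the pair $(T_2A,\phi'T_2A')$. The isogeny $\phi$ becomes $2:T\to T'$, and $\mathbf T^\dagger$ is the pair of $(A',\lambda',\ker\phi')$.

A *frame* is an identification $T=X\oplus Y$, with $X=Y=\mathbb Z_2^g$, such that $T'=X\oplus2Y$ and the form is a unit multiple of the standard one. Frames exist because $W$ is Lagrangian in $T/2T$ and symplectic bases lift. In a frame, $G$ acts through
$$\Gamma=\left\{\sigma=\begin{pmatrix}a&b\\2c&d\end{pmatrix}\in\mathrm{GSp}_{2g}(\mathbb Z_2)\ :\ c\in M_g(\mathbb Z_2)\right\}.$$
Modulo 2, put
$$\beta_\sigma=bd^{-1},\qquad \beta'_\sigma=ca^{-1},\qquad u_\sigma=\operatorname{diag}\beta_\sigma\in W,\qquad u'_\sigma=\operatorname{diag}\beta'_\sigma\in W'.$$
The matrices $\beta_\sigma,\beta'_\sigma$ are symmetric because $\sigma Y$ and $\sigma X$ are Lagrangian. Block multiplication shows that $\beta$ and $\beta'$ are 1-cocycles with values in $\operatorname{Hom}(W',W)$ and $\operatorname{Hom}(W,W')$. Taking the diagonal of a symmetric matrix over $\mathbb F_2$ is equivariant, so $u$ and $u'$ are cocycles too.

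The quadratic form $Q(x,y)=x\cdot y$ on $T/2T$ satisfies
$$Q(\sigma t)=Q(t)+\langle u_\sigma,\sigma t\rangle. \tag{1}$$
Thus $u$ represents the torsor of quadratic refinements of the form on $T/2T$. For a triple, this is the torsor of symmetric line bundles inducing $\lambda$ [PR, §3]. By symmetry, $u'$ plays the same role for $T'$ and $\lambda'$.

### The cochain $\varepsilon$

Let $\beta,\beta'$ be any symmetric matrices over $\mathbb F_2$, with diagonals $u,u'$. Lift all four to $\mathbb Z/4$, keeping the matrices symmetric, and define
$$f(\beta,\beta')=u^\top\beta'u+u'^\top\beta u'-\operatorname{tr}(\beta\beta')\in\mathbb Z/4 .$$
The lifts of $u,u'$ do not matter, since the matrices are symmetric. Adding $2B$ to the lift of $\beta'$ changes $f$ by $2(u^\top Bu-\operatorname{tr}\beta B)$. This is zero, as both terms in the bracket are $\sum B_{ii}u_i$ modulo 2. The same holds for $\beta$. So $f$ is well defined, and hence $\mathrm{GL}(W)$-invariant.

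Each of the three terms of $f$ is $u\cdot u'$ modulo 2, so $f\equiv\operatorname{tr}(\beta\beta')$. Also
$$f(\beta_1+\beta_2,\beta')=f(\beta_1,\beta')+f(\beta_2,\beta')+2u_1^\top\beta'u_2, \tag{2}$$
and similarly in the second variable.

For $\sigma,\tau\in\Gamma$ put
$$F(\sigma,\tau)=f(\beta_\sigma,\sigma\beta'_\tau)\in\mathbb Z/4,\qquad \kappa(\sigma,\tau)=u_\sigma^\top\,\beta'_{\sigma\tau}\,(\sigma u_\tau)\in\mathbb F_2 .$$
Define $z_\sigma\in\{0,1\}\subset\mathbb Z$ by $\det a_\sigma\equiv(-1)^{z_\sigma}\pmod 4$. Since $a_{\sigma\tau}=a_\sigma a_\tau+2b_\sigma c_\tau$, we have
$$\partial z(\sigma,\tau)\equiv\operatorname{tr}(b_\sigma c_\tau a_\tau^{-1}a_\sigma^{-1})\equiv\operatorname{tr}(\beta_\sigma\cdot\sigma\beta'_\tau)\equiv F(\sigma,\tau). \tag{3}$$
We may therefore define
$$\varepsilon=\tfrac12(F-\partial z)+\kappa\in C^2(\Gamma,\mathbb F_2).$$

**Lemma 2.1.** $\partial\varepsilon=(\beta'\cup u)\cup u+(\beta\cup u')\cup u'$.

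*Proof.* Evaluate at $(\sigma,\tau,\upsilon)$. For a cocycle $x$ write $x_1=x_\sigma$, $x_2=\sigma x_\tau$, $x_3=\sigma\tau x_\upsilon$. By invariance of $f$ and (2),
$$\begin{aligned}\partial F&=f(\beta_2,\beta'_3)-f(\beta_1+\beta_2,\beta'_3)+f(\beta_1,\beta'_2+\beta'_3)-f(\beta_1,\beta'_2)\\&=2u_1^\top\beta'_3u_2+2u_2'^\top\beta_1u'_3 .\end{aligned}$$
Expanding $\kappa=u_1^\top(\beta'_1+\beta'_2)u_2$ gives $\partial\kappa=u_1^\top\beta'_3u_2+u_2^\top\beta'_1u_3$. Hence $\partial\varepsilon=u_2^\top\beta'_1u_3+u_2'^\top\beta_1u'_3$. ∎

### The class $\mathfrak e$

By *lifts* we mean cocycles $p\in Z^1(G,T')$ and $p'\in Z^1(G,T)$ that reduce to $u$ in $W$ and to $u'$ in $W'$. Write
$$p\equiv(u,2\gamma)\pmod{2T'},\qquad p'\equiv(\gamma',u')\pmod{2T},$$
with $\gamma\in C^1(G,W')$ and $\gamma'\in C^1(G,W)$. The cocycle conditions give $\partial\gamma=\beta'\cup u$ and $\partial\gamma'=\beta\cup u'$. By Lemma 2.1 we obtain a class
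$$\mathfrak e=[\varepsilon+\gamma\cup u+\gamma'\cup u']\in H^2(G,\mathbb F_2).$$

**Lemma 2.2.** *(a) Given lifts in one frame, there are cohomologous lifts in any other frame with the same class $\mathfrak e$.*

*(b) The class $\mathfrak e$ is additive in orthogonal sums, and is unchanged when the form is negated.*

*Proof.* (a) Let $\hat\Gamma\subset(T'\oplus T)\rtimes\Gamma$ be the subgroup of elements $(t',t,\sigma)$ with $t'\mapsto u_\sigma$ and $t\mapsto u'_\sigma$. Lifts amount to a homomorphism $G\to\hat\Gamma$ over $\Gamma$, and $\mathfrak e$ is pulled back from $H^2(\hat\Gamma,\mathbb F_2)$. Two frames differ by an element of $\Gamma$. Conjugate by a preimage of it in $\hat\Gamma$. This changes the frame and alters $p,p'$ by coboundaries. It preserves $\mathfrak e$, because inner automorphisms act trivially on cohomology.

(b) All terms are additive except $z=z_1+z_2-2z_1z_2$, and the last term alters $\varepsilon$ by a coboundary. A frame for a form is also a frame for its negative. ∎

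Now let $U\subset V$ be a $G$-stable Lagrangian subspace. Put $N=U\cap T$, $N'=U\cap T'$ and $r=\ell(N/N')$. Split $X=X_1\oplus X_2$ and $Y=Y_1\oplus Y_2$ into the first $g-r$ and the last $r$ coordinates. There is a frame with $N=X_1\oplus Y_2$: choose a symplectic basis of $T/2T$ adapted to the two Lagrangians $W$ and $N/2N$, and lift it, starting with the vectors in $N/2N$. Call such a frame *adapted*.

**Lemma 2.3.** *In an adapted frame, $u$ takes values in $N/2N$. Given lifts, let $q=\frac12(p\bmod N)\in Z^1(G,T/N)$, and define $q'\in Z^1(G,T'/N')$ by symmetry. Then*
$$\mathfrak e=[z\cup z]+[q\cup u]+[q'\cup u'],$$
*and $z$ is the quadratic character $\chi^r\det U$ modulo 4.*

*Proof.* Stability of $N$ means that $a_{21}=c_{11}=b_{22}=d_{12}=0$. So $\beta_{22}=\beta'_{11}=0$, whence $u\in X_1/2$ and $u'\in Y_2/2$. It follows that $q,q'$ are defined, that $\gamma\cup u=q\cup u$ and $\gamma'\cup u'=q'\cup u'$, and that $\kappa=0$.

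Compute $f$ using lifts with the same vanishing blocks. Only the trace term survives, and
$$F(\sigma,\tau)=2\operatorname{tr}\big((\beta_\sigma)_{12}(\sigma\beta'_\tau)_{21}\big).$$
We have $(a_{\sigma\tau})_{11}=(a_\sigma)_{11}(a_\tau)_{11}+2(b_\sigma)_{12}(c_\tau)_{21}$. So the calculation (3), applied to $\det a_{11}$, shows that $F/2$ is a coboundary.

If $\sigma$ has matrix $\sigma_N$ on $N$, it has matrix $\chi(\sigma)\sigma_N^{-\top}$ on $T/N$. The upper left block of the first is $a_{11}$, and the lower right block of the second is $a_{22}$. Jacobi's identity for complementary minors gives
$$\det a=\det a_{11}\det a_{22}=\chi^r(\det a_{11})^2/\det\sigma_N .$$
This identifies $z$. Since $z$ is a character, $\frac12\partial z=z\cup z$. ∎

## 3. The local terms and Theorem A

Let $k$ be a local field of characteristic 0 and $G=G_k$. A *local condition* is a subspace $\Lambda\subset H^1(k,V)$ that is its own annihilator under Tate duality. Let $L(T)\subset H^1(k,T)$ be its preimage. By local duality, the annihilator of $L(T)$ in $H^1(k,V/T)$ is the image of $\Lambda$, and the image of $L(T)$ in $H^1(k,T/2T)$ is its own annihilator.

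For an abelian variety we always take $\Lambda$ to be spanned by the Kummer image. Then $L(T)$ is the 2-adic completion of $A(k)$.

**Lemma 3.1.** *There are lifts with $[p]\in L(T')$ and $[p']\in L(T)$. The element $e(\mathbf T)=\operatorname{inv}\mathfrak e\in\mathbb F_2$ does not depend on these lifts or on the frame.*

*Proof.* For $y\in Z^1(k,T/2T)$, equation (1) gives $\partial(Q\circ y)=y\cup y+u\cup y$. So $u$ annihilates the image of $L(T)$, and therefore lies in it. After adjusting by a coboundary we obtain $p$. The lift $p'$ exists by symmetry.

Two choices of $p$ differ by $2y$ with $[y]\in L(T)$. This changes $e$ by $\operatorname{inv}(y\cup u)=0$. The same holds for $p'$. Independence of the frame follows from Lemma 2.2(a). ∎

For nonarchimedean $k$ we always assume $V^G=0$, which holds for abelian varieties, and we put $j(\mathbf T)=i(2:L(T)\to L(T'))$. For a triple this is the $j$ of §1. Over any local field, write
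$$s=j+e\in\mathbb F_2 .$$

**Lemma 3.2.** *If the residue characteristic is odd and $V$ is unramified, then $j=e=0$.*

*Proof.* Frobenius has no eigenvalue 1 on $V$ or on $V(-1)\cong V^*$. So all cocycles in $T$ and $T'$ are unramified, and $\mathfrak e$ is inflated from $H^2(\hat{\mathbb Z},\mathbb F_2)=0$. Both $L(T)$ and $L(T')$ have order $|\det(\mathrm{Frob}-1)|_2^{-1}$. ∎

The next lemma is due to Poonen and Stoll [PS].

**Lemma 3.3.** *Let $M$ be a finite abelian 2-group with a perfect pairing into $\mathbb Q/\mathbb Z$. Suppose $\theta\in M[2]$ satisfies $(x,x)=(x,\theta)$ for all $x$. Then $\ell(M)$ is odd if and only if $(\theta,\theta)\neq0$.*

*Proof.* The pairing is antisymmetric, and alternating on $\theta^\perp$. If $(\theta,\theta)=0$, it is perfect on $\theta^\perp/\langle\theta\rangle$. Otherwise $M=\langle\theta\rangle\oplus\theta^\perp$. A finite group with a perfect alternating pairing has square order. ∎

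**Proof of Theorem A.** Almost all terms vanish by Lemma 3.2. Up to isogenies of odd degree, $\phi'$ is dual to $\phi$. The Greenberg–Wiles formula [NSW, 8.7.9] for the $\phi$- and $\phi'$-Selmer groups gives
$$\sum_vj_v\equiv i(\phi|_{A(K)})+i(\phi'|_{A'(K)})+\ell(\text{Ш}(A)[\phi])+\ell(\text{Ш}(A')[\phi']).$$
The first two terms add up to $\operatorname{rk}A$. Both isogenies are surjective on the divisible parts of Ш, which therefore contribute the corank of $\text{Ш}(A)[2^\infty]$. On $\text{Ш}_{\rm nd}$ the maps $\phi,\phi'$ are adjoint for the Cassels–Tate pairings, so $\ell(\ker\phi')=\ell(\operatorname{coker}\phi)$ there. Hence
$$\sum_vj_v\equiv\operatorname{rk}_2A+\ell(\text{Ш}_{\rm nd}(A))+\ell(\text{Ш}_{\rm nd}(A')).$$
It remains to prove the second congruence of the theorem.

Let $\theta\in\text{Ш}(A)$ and $\theta'\in\text{Ш}(A')$ be the images of $u$ and $u'$. Then $\lambda\theta$ is the torsor of line bundles inducing $\lambda$. By [PS, Thm. 5], the Cassels–Tate pairing attached to $\lambda$ satisfies $(x,x)=(x,\theta)$. Likewise for $\theta'$.

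We compute $(\theta,\theta)$ by the Weil pairing definition [PS, §12.2], in a fixed global frame. That definition takes a cochain $\tilde u$ lifting $u$ to $T/4T$, local Kummer cocycles $p_v$ lifting $u$, and a cochain $\varepsilon_1\in C^2(K,\bar K^\times)$ with $\partial\varepsilon_1=\frac12\partial\tilde u\cup u$. It gives
$$(\theta,\theta)=\sum_v\operatorname{inv}_v\big(\tfrac12(\tilde u-p_v)\cup u-\varepsilon_1\big).$$
Take $\tilde u$ with values in $X/4X$. The images in $W'$ of $\frac12\partial\tilde u$ and $\frac12(\tilde u-p_v)$ are then $\beta'\cup u$ and $\gamma_v$. Thus
$$(\theta,\theta)=\sum_v\operatorname{inv}_v(\gamma_v\cup u-\varepsilon_1),\qquad\partial\varepsilon_1=(\beta'\cup u)\cup u.$$
By symmetry,
$$(\theta',\theta')=\sum_v\operatorname{inv}_v(\gamma'_v\cup u'-\varepsilon_2),\qquad \partial\varepsilon_2=(\beta\cup u')\cup u'.$$
By Lemma 2.1, $\varepsilon+\varepsilon_1+\varepsilon_2$ is a global cocycle, so its invariants sum to zero. Therefore $(\theta,\theta)+(\theta',\theta')=\sum_ve_v$. Now apply Lemma 3.3. ∎

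## 4. Galois-stable Lagrangian subspaces

In this section $k$ is nonarchimedean. Put $n=[k:\mathbb Q_2]$ if the residue characteristic is 2, and $n=0$ otherwise. Then $\dim\Lambda=ng$.

For a representation $M$ of $G_k$, define $\nu(M)\in\mathbb F_2$ by $(\det M)(-1)=(-1)^{\nu(M)}$, using local class field theory. Then $\nu(\chi)\equiv n$. For a quadratic character $\psi$ we have $\nu(\psi)=\operatorname{inv}(\psi\cup\psi)$.

**Proposition 4.1.** *Let $U\subset V$ be a stable Lagrangian subspace, and let $S(U)\subset H^1(k,U)$ be the preimage of $\Lambda$. Then*
$$s(\mathbf T)\equiv\dim S(U)+\nu(U).$$

*Proof.* Work in an adapted frame. Let $S(N)\subset H^1(N)$ be the preimage of $L(T)$. Define $E$ by the exact sequence
$$0\to H^0(T/N)\to S(N)\to L(T)\to H^1(T/N)\to E\to0,$$
and define $E'$ in the same way from $T'$.

*Step 1: an Euler characteristic.* Multiplication by 2 maps this sequence to the one for $T'$. Write $i(\cdot)$ for the index of the induced map on a term. The alternating sum of these indices is zero. We have three further relations.

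- The cokernel of $2:T/N\to T'/N'$ has length $r$. Tate's Euler characteristic formula gives $\sum_{m=0}^2i(H^m(T/N))\equiv nr$.
- The group $H^2(T/N)$ is finite and dual to $H^0(U/N)=S(N)_{\rm tors}$. So $i(H^2(T/N))=i(S(N)_{\rm tors})$.
- Since $\Lambda=\Lambda^\perp$, the lattices $E/{\rm tors}$ and $S(N)/{\rm tors}$ are dual. The transpose of $2:E\to E'$ is induced by $N'\subset N$. So $i(E/{\rm tors})+i(S(N)/{\rm tors})=\dim S(U)$.

Together these give
$$j\equiv nr+\dim S(U)+\ell(E_{\rm tors})+\ell(E'_{\rm tors}). \tag{4}$$

*Step 2: $\ell(E_{\rm tors})\equiv\operatorname{inv}(q\cup u)$.* We use a local analogue of Flach's form of the Cassels–Tate pairing [Fl]. The Pontryagin dual of $E$ is the group $\mathcal S$ of classes in $H^1(U/N)$ whose image in $H^1(V/T)$ comes from $\Lambda$. The dual of $E_{\rm tors}$ is $\mathcal S/\operatorname{im}S(U)$.

For $x\in\mathcal S$, lift a representing cocycle to a cochain $\tilde x\in C^1(U)$. Also lift it to a cocycle $\hat x\in Z^1(V)$ with class in $\Lambda$. Then $t=\tilde x-\hat x$ takes values in $T$ and is a cocycle modulo $N$. Its class $\delta(x)\in E$ is independent of the choices. It vanishes exactly when $\hat x$ can be chosen with values in $U$, that is, when $x\in\operatorname{im}S(U)$. Define
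$$(x,y)=\operatorname{inv}(\delta(x)\cup y)\qquad(x,y\in\mathcal S).$$
The class $\theta=[u/2]$ lies in $\mathcal S$, with $\hat\theta=p/2$ and $\delta(\theta)=-[q]$. So $(\theta,\theta)=\operatorname{inv}(q\cup u)$.

We claim that $(x,x)=(x,\theta)$. At $(\sigma,\tau)$ write
$$x_1=\tilde x_\sigma,\quad x_2=\sigma\tilde x_\tau,\quad t_1=t_\sigma,\quad t_2=\sigma t_\tau,\quad \mu=\partial\tilde x=\partial t\in N .$$
Let $h_\sigma=\langle t_\sigma,\tilde x_\sigma\rangle$. Since $U$ is isotropic,
$$\begin{aligned}\partial h&=-\langle t_1,x_2\rangle-\langle t_2,x_1\rangle+\langle t_1+t_2,\mu\rangle,\\ \hat x\cup\hat x&=-\langle t_1,x_2\rangle+\langle t_2,x_1\rangle+\langle t_1,t_2\rangle .\end{aligned}$$
Adding these,
$$t\cup\tilde x=-\tfrac12\partial h-\tfrac12\,\hat x\cup\hat x+\tfrac12\big(\langle t_1,t_2\rangle+\langle t_1+t_2,\mu\rangle\big).$$
The first two terms on the right are coboundaries, the second because $\Lambda$ is isotropic. For the third, use $t_{\sigma\tau}=t_1+t_2-\mu$, the vanishing of $Q$ on $N$, and (1):
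$$\langle t_1,t_2\rangle+\langle t_1+t_2,\mu\rangle\equiv\partial(Q\circ t)+u\cup t .$$
This proves the claim.

The claim implies that the pairing is antisymmetric. It is therefore perfect on $\mathcal S/\operatorname{im}S(U)$, and Lemma 3.3 completes Step 2.

*Step 3.* By symmetry, $\ell(E'_{\rm tors})\equiv\operatorname{inv}(q'\cup u')$. Lemma 2.3 now gives
$$e\equiv nr+\nu(U)+\ell(E_{\rm tors})+\ell(E'_{\rm tors}).$$
Add this to (4). ∎

**Corollary 4.2.** *The invariant $s(\mathbf T)$ depends only on $V$, its form and $\Lambda$.*

*Proof.* Let $\mathbf T_1,\mathbf T_2$ be pairs in $V$. Apply Proposition 4.1 to $\mathbf T_1\oplus\mathbf T_2$, with the form negated on the second summand and $U$ the diagonal. This gives $s(\mathbf T_1)+s(\mathbf T_2)\equiv\dim\Lambda+\nu(\chi^g)\equiv0$. ∎

**Corollary 4.3.** *Let $k'/k$ be a quadratic extension with character $\psi$, and suppose $V^{G_{k'}}=0$. Choose local conditions for $V$ and $V\otimes\psi$, and use their direct sum over $k'$. Then*
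$$s(\mathbf T)+s(\mathbf T\otimes\psi)\equiv s(\mathbf T|_{k'})+g\,\nu(\psi).$$

*Proof.* Let $\mathbf I=\mathbf T^\dagger\otimes\mathbb Z_2[\operatorname{Gal}(k'/k)]$, with the two group elements orthonormal. Its ambient symplectic space is $V\perp(V\otimes\psi)$. By Corollary 4.2, the left side equals $s(\mathbf I)$. Shapiro's lemma gives
$$j(\mathbf I)=j(\mathbf T^\dagger|_{k'})=2ng-j(\mathbf T|_{k'}).$$
Also $e(\mathbf T|_{k'})=2e(\mathbf T)=0$.

To compute $e(\mathbf I)$, use two copies of a frame and of lifts for $\mathbf T^\dagger$. The terms $\kappa$, $\gamma\cup u$ and $\gamma'\cup u'$ are doubled, so they vanish. The term $F$ becomes $2F$, which contributes a coboundary by (3). Finally $\det a$ becomes $\psi^g(\det a)^2$. Hence $e(\mathbf I)=g\operatorname{inv}(\psi\cup\psi)$. ∎

## 5. Good reduction in residue characteristic 2

**Proposition 5.1.** *For a triple with good reduction over a finite extension $k/\mathbb Q_2$, we have $s=0$.*

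We place the triple in a family over a regular base that is generically ordinary in characteristic 2, and then use purity of the Brauer group.

Let $\mathcal Y$ be the moduli stack over $\mathbb Z_2$ of data $(A,\lambda,A',\lambda',\phi,\phi')$ of abelian schemes, polarisations and isogenies, with the given dimension and degrees, satisfying $\phi'\phi=2$ and $\phi^*\lambda'=2\lambda$. Our triple gives a point $y\in\mathcal Y(\mathcal O_k)$.

The ordinary locus is dense in $\mathcal Y_{\mathbb F_2}$. For principal polarisations this is [Yu, Prop. 3.1], which builds on work of Ngô and Genestier. The case of odd degree follows by Serre–Tate theory, since over $\bar{\mathbb F}_2$ such a polarisation is the pullback of a principal one by an isogeny of odd degree.

**Lemma 5.2.** *The point $y$ factors through a map $\operatorname{Spec}R\to\mathcal Y$, where $R$ is a henselian regular local ring of mixed characteristic $(0,2)$ with finite residue field, and every height one prime of $R$ containing 2 maps to the ordinary locus.*

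*Proof.* We use the local model method of [DP, dJ], and a resolution in the style of Faltings [Fa].

*The local model.* Let $H,H'$ be the de Rham homology bundles of $A,A'$ on $\mathcal Y$. They carry perfect alternating forms for which $\phi$ and $\phi'$ are adjoint, and Lagrangian Hodge subbundles $\mathcal F,\mathcal F'$.

Let $\tilde{\mathcal Y}\to\mathcal Y$ parametrise Lagrangian subbundles $\mathcal P\subset H'$ and $\mathcal Q\subset H$, with a basis of $\mathcal P$, such that
$$H=\phi'\mathcal P\oplus\mathcal Q=\mathcal F\oplus\mathcal Q,\qquad H'=\mathcal P\oplus\phi\mathcal Q=\mathcal P\oplus\mathcal F'.$$
Include also a basis of the sections of the cube of the pullback of the Poincaré bundle by $(1,\lambda)$. Then $\tilde{\mathcal Y}$ is a scheme, smooth over $\mathcal Y$.

The point $y$ lifts to $\tilde{\mathcal Y}(\mathcal O_k)$. Indeed, over the residue field, Dieudonné theory gives $\ker\phi=\operatorname{im}\phi'$ and $\ker\phi'=\operatorname{im}\phi$. These spaces are isotropic and their dimensions add up to $2g$, so they are Lagrangian. Two Lagrangians have a common Lagrangian complement over any field, as one sees in a symplectic basis adapted to both. Choose $\mathcal Q$ complementary to $\mathcal F$ and $\ker\phi$. Choose $\mathcal P$ complementary to $\mathcal F'$ and $\ker\phi'$. Then lift by smoothness.

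On $\tilde{\mathcal Y}$, both $H$ and $H'$ are identified with $\mathcal P\oplus\mathcal Q=\mathcal O^g\oplus\mathcal O^g$. Here $\phi=\operatorname{diag}(2,1)$ and $\phi'=\operatorname{diag}(1,2)$. The Hodge bundles are graphs $\mathcal F=\{(x,Mx)\}$ and $\mathcal F'=\{(M'x,x)\}$ of symmetric matrices. Compatibility with $\phi$ and $\phi'$ says exactly that $MM'=2$. We obtain a map
$$\tilde{\mathcal Y}\to\mathbb M=\{(M,M')\text{ symmetric}:MM'=2\}.$$

This map is smooth at points of characteristic 2. To see this, take a square-zero thickening of Artinian local rings and a lift of $(M,M')$. The crystals lift $H$, $H'$, their forms, $\phi$ and $\phi'$. Lift $\mathcal P$, $\mathcal Q$ and the basis arbitrarily. The lifted matrices define Lagrangian lifts of $\mathcal F,\mathcal F'$ compatible with $\phi,\phi'$. Grothendieck–Messing theory then gives the required deformation.

*A regular scheme over $\mathbb M$.* Let $\varpi$ be a uniformiser of $k$. At our $\mathcal O_k$-point, take a Jordan splitting
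$$M=h^\top\operatorname{diag}(\varpi^{a_1}B_1,\dots,\varpi^{a_m}B_m)\,h .$$
Here $h$ is invertible, $B_i$ is invertible and symmetric of size $g_i$, and $0\le a_1<\dots<a_m$. Since $M'$ is integral, $\varpi^{a_m}$ divides 2.

Let $Z$ be the $\mathbb Z_2$-scheme of tuples $(h,B_1,\dots,B_m,\xi_0,\dots,\xi_m)$, with $h$ and $B_i$ of these shapes and $\xi_0\cdots\xi_m=2$. It is regular. Map it to $\mathbb M$ by
$$M=h^\top\operatorname{diag}(\xi_0\cdots\xi_{i-1}B_i)\,h,\qquad M'=h^{-1}\operatorname{diag}(\xi_i\cdots\xi_mB_i^{-1})\,h^{-\top}.$$
By construction, our point of $\mathbb M(\mathcal O_k)$ lifts to $Z(\mathcal O_k)$.

The components of $Z_{\mathbb F_2}$ are the loci $\xi_i=0$. Put $\rho=g_1+\dots+g_i$. The image of the $i$-th component contains the $\mathrm{GL}_g$-orbit of
$$\big(\operatorname{diag}(1_\rho,0),\ \operatorname{diag}(0,1_{g-\rho})\big).$$
This orbit is open in $\mathbb M_{\bar{\mathbb F}_2}$. Indeed, within the open set where $\operatorname{rank}M\ge\rho$ and $\operatorname{rank}M'\ge g-\rho$, it is the locus where neither matrix is both nonzero and alternating. So generic points of $Z_{\mathbb F_2}$ map to generic points of $\mathbb M_{\mathbb F_2}$.

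Let $\mathcal Z=\tilde{\mathcal Y}\times_{\mathbb M}Z$. By smoothness, $\mathcal Z$ is regular along its special fibre, and the generic points of that fibre map to generic points of $\mathcal Y_{\mathbb F_2}$. These are ordinary. Take $R$ to be the henselian local ring of $\mathcal Z$ at the specialisation of our $\mathcal O_k$-point. ∎

**Proof of Proposition 5.1.** Let $\phi:\mathcal A\to\mathcal A'$ be the family over $R$. Its Tate modules form a pair for $\pi_1(\operatorname{Spec}R[1/2])$.

The rigidified line bundles inducing $\lambda$ form a torsor under $\mathcal A^\vee$ [DP, §1.2]. It is trivial over $R$, by Lang's theorem and Hensel's lemma. If $\mathcal L$ is such a bundle, the torsor of symmetric bundles inducing $\lambda$ is the Kummer class of $[-1]^*\mathcal L\otimes\mathcal L^{-1}\in\mathcal A^\vee(R)$.

Since $\lambda$ has odd degree, $u$ therefore has a lift $p$ that is a Kummer cocycle of a point of $\mathcal A(R)$. Choose $p'$ by symmetry. We obtain $\mathfrak e\in\operatorname{Br}(R[1/2])$, whose specialisation to $k$ has invariant $e$.

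Let $\alpha\in R$ be the determinant of $\operatorname{Lie}\phi$ in some bases. It divides $2^g$, so we may define
$$\mathfrak b=\mathfrak e+(\alpha,5)\in\operatorname{Br}(R[1/2]),$$
where $(\,,)$ denotes a quaternion class. We claim that $\mathfrak b=0$.

By purity [Če, Thm. 1.2], $\operatorname{Br}R$ is the intersection of the groups $\operatorname{Br}R_{\mathfrak p}$ over the primes $\mathfrak p$ of height one. Also $\operatorname{Br}R=0$, because $R$ is henselian with finite residue field. So fix a height one prime $\mathfrak p\ni2$. Let $\mathcal O$ be the henselisation of $R_{\mathfrak p}$ and $\mathcal K$ its fraction field. By excision, it suffices to show that $\mathfrak b_{\mathcal K}\in\operatorname{Br}\mathcal O$.

Over $\mathcal O$ the reduction is ordinary. The Tate module $N$ of the connected part of the 2-divisible group is a stable Lagrangian, and $T/N$ is unramified. Pass to an adapted frame by Lemma 2.2(a), and consider the terms in Lemma 2.3.

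- The cocycle $q$ is unramified, because $2q$ is the image of a Kummer cocycle of an $\mathcal O$-point in the étale quotient $T/N$.
- The image of $u$ in $H^1(\mathcal K,\mathcal A[2])$ extends to a flat cohomology class over $\mathcal O$. For the étale quotient of $\mathcal A[2]$, restriction from $\mathcal O$ to $\mathcal K$ is bijective on $H^0$ and injective on $H^1$. The connected–étale sequence then shows that $u\in H^1(\mathcal K,N/2N)$ comes from $H^1_{\rm fl}(\mathcal O,\mathcal A[2]^0)$.
- Hence $q\cup u$ comes from $H^2_{\rm fl}(\mathcal O,\mu_2)$. By symmetry, so does $q'\cup u'$.
- The character $\det N$ is $\chi^g$ times an unramified character. So $z\cup z=(g+r)(-1,-1)$ modulo $\operatorname{Br}\mathcal O$.
- On the formal tori, $\phi$ corresponds to $2:N\to N'$, which has index $2^{g-r}$. So $\alpha\in2^{g-r}\mathcal O^\times$. As $\mathbb Q_2(\sqrt5)/\mathbb Q_2$ is unramified, $(\alpha,5)=(g-r)(2,5)$ modulo $\operatorname{Br}\mathcal O$.

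Since $(-1,-1)=(2,5)$ in $\operatorname{Br}\mathbb Q_2$, the claim follows.

Specialising to $k$ gives
$$e=\operatorname{inv}_k(\alpha,5)\equiv\operatorname{ord}_2N_{k/\mathbb Q_2}(\alpha).$$
Schaefer's formula [Sc, Lemma 3.8] says that $2^j$ is $|\alpha|_k^{-1}$ times the ratio of the Tamagawa numbers of $A'$ and $A$. Both Tamagawa numbers are 1 here. So $j=\operatorname{ord}_2N_{k/\mathbb Q_2}(\alpha)$, and $s=0$. ∎

## 6. Proof of Theorem B

**Archimedean fields.** Here $w(A/k)=(-1)^g$. Over $\mathbb C$ we have $j=-g$ and $e=0$.

Over $\mathbb R$, let $U$ be the $(-1)$-eigenspace of complex conjugation, which is Lagrangian. The action on $T/N$ and $T'/N'$ is trivial, so $q=q'=0$. Lemma 2.3 gives $e\equiv g+r$.

We may compute $j$ on $A(\mathbb R)[2^\infty]$, since the quotient by this subgroup is uniquely 2-divisible. As $H^1(\mathbb R,U/N)=0$, there is an exact sequence
$$0\to\tfrac12N/N\to A(\mathbb R)[2^\infty]\to V/(U+T)\to0,$$
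and similarly for $A'$. The two left terms both have order $2^g$. On the right terms, $\phi$ is surjective with kernel of order $2^r$. So $j=-r$ and $s\equiv g$.

**Removing the toric part.** Let $k$ be nonarchimedean. Raynaud's uniformisation (see [FC, Ch. II–III] and [Sa]) gives a semiabelian variety
$$0\to\mathbb T\to\tilde A\to A_0\to0$$
and a rigid analytic homomorphism $\tilde A\to A$. The variety $A_0$ has good reduction over any field where $A$ is semistable.

The subspace $U=V_2\tilde A\subset V$ is the annihilator of $V_2\mathbb T$. The induced form on $V_0=V_2A_0=U/V_2\mathbb T$ comes from a polarisation of $A_0$. The images of $T\cap U$ and $T'\cap U$ form a pair in $V_0$, which makes $A_0$ part of a triple.

Let $\mathbb X$ be the rational character group of $\mathbb T$, and put $m=\dim\mathbb X^{G}$. The Weil–Deligne representation of $A$ is the sum of that of $A_0$ and $\mathbb X\otimes\mathrm{sp}(2)$, with the usual normalisation [Sa]. Hence
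$$w(A/k)=(-1)^{m+\nu(\mathbb X)}\,w(A_0/k). \tag{5}$$

Embed $U$ diagonally in $V\oplus V_0$, with the form negated on $V_0$. It is a stable Lagrangian, and we compute $S(U)$.

The group $H^1(k,\mathbb T)$ is finite. So $H^1(k,V_2\mathbb T)$ is spanned by Kummer classes, and $\tilde A(k)\to A_0(k)$ has finite cokernel. Thus the preimage in $H^1(k,U)$ of the local condition for $A_0$ is spanned by Kummer classes of $\tilde A(k)$. These map into the local condition for $A$. Therefore $S(U)$ is this whole preimage, and
$$\dim S(U)=(n\dim\mathbb T+m)+n\dim A_0=ng+m .$$
Also $\nu(U)\equiv ng+\nu(\mathbb X)$. Proposition 4.1 gives
$$s(A)+s(A_0)\equiv m+\nu(\mathbb X).$$
By (5), we may replace $A$ by $A_0$. Three cases remain.

**Good reduction.** Here $w=1$, and $s=0$ by Lemma 3.2 or Proposition 5.1.

**The twist of a variety with good reduction by a quadratic character $\psi$.** Here $w=\psi(-1)^g$. Corollary 4.3 and the previous case give $s\equiv g\,\nu(\psi)$.

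For the last case we need a simple lemma.

**Lemma 6.1.** *If $G$ acts on $V$ through a pro-2 group, then $V$ contains a pair $(T,T')$. One may take $T$ to contain any given stable lattice on which the form is integral.*

*Proof.* Enlarge the given lattice to a maximal stable lattice $T$ on which the form is integral. If its dual $T^*$ were larger, $G$ would fix an element of order 2 in $T^*/T$. Adjoining it preserves integrality, since the form is alternating. So $T=T^*$. The number of Lagrangians in $T/2T$ is $\prod_{i=1}^g(2^i+1)$, which is odd, so one of them is stable. Let $T'$ be its preimage. ∎

**Odd residue characteristic, with good reduction over a ramified quadratic extension.** Let $\psi$ be the character of the extension. The eigenspaces of inertia give $V=V_+\perp V_-$, with $V_+$ and $V_-\otimes\psi$ unramified. If $\dim V_-=2g_-$, then $w=\psi(-1)^{g_-}$.

As in [Mo], we may make an unramified base change of odd degree $d$. It clearly preserves $w$ and $e$. To see that it preserves $j$ modulo 2, recall that $j$ is the 2-adic valuation of a ratio of Tamagawa numbers [Sc, Lemma 3.8]. For each of $A$ and $A'$, Grothendieck's pairing and the polarisation make the 2-part $\Phi$ of the geometric component group self-dual. So the Frobenius eigenspaces for $\zeta$ and $\zeta^{-1}$ in $\Phi\otimes\mathbb Z_2[\mu_d]$ have equal length, for every $\zeta\in\mu_d$. Hence $\ell(\Phi^{\mathrm{Frob}^d})\equiv\ell(\Phi^{\mathrm{Frob}})$.

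After such a base change, the Galois image is a pro-2 group. By Lemma 6.1, both $V_+$ and $V_-$ contain pairs. By Corollary 4.2, $s=s(V_+)+s(V_-)$. Lemma 3.2 and Corollary 4.3 give $s(V_+)=0$ and $s(V_-)\equiv g_-\nu(\psi)$. This completes the proof of Theorem B. ∎

## 7. Global consequences

**Proof of Theorem C.** Case 1 follows from Theorems A and B.

Selmer ranks, root numbers and admissibility are invariant under isogeny. So case 2 follows from case 1 applied to $\operatorname{Jac}C\times P$. By Docking's local formula, his conjecture is exactly the 2-parity conjecture for this variety.

In case 3 the Galois image on $V_2A$ is a pro-2 group. Choose any polarisation. The pair given by Lemma 6.1, with $T\supset T_2A$, defines a triple isogenous to $A$. Apply case 1.

For the last assertion, let $K'/K$ be the quadratic extension. The Weil restriction $\operatorname{Res}_{K'/K}(A_{K'})$ has a polarisation of odd degree, and the diagonal copy of $A[2]$ is a stable maximal isotropic subgroup. The Weil restriction is semistable at the finite places unramified in $K'$. The other finite places are odd, and there it becomes semistable over a quadratic extension. So case 1 applies to it. Its Selmer rank and root number are those of $A/K'$. ∎

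**Proof of Theorem D.** We use the following theorem of T. and V. Dokchitser [DM, Thm. B.1]. Let $K'/K$ be a finite Galois extension, and let $A/K$ be semistable and principally polarised. Suppose $\text{Ш}(A/K')[p^\infty]$ is finite for every odd $p$ dividing $[K':K]$. If the parity conjecture holds for $A$ over $K'^H$ for every 2-subgroup $H\le\operatorname{Gal}(K'/K)$, then it holds over $K$.

Take $K'=K(A[2])$. Over each $K'^H$, the 2-parity conjecture holds by Theorem C(3). The group $\text{Ш}(A/K'^H)[2^\infty]$ is finite, because its restriction map to $\text{Ш}(A/K')[2^\infty]$ has finite kernel. So the parity conjecture holds over each $K'^H$, and hence over $K$. ∎

## References

- [Če] K. Česnavičius, *Purity for the Brauer group*, Duke Math. J. 168 (2019).
- [CFKS] J. Coates, T. Fukaya, K. Kato, R. Sujatha, *Root numbers, Selmer groups, and non-commutative Iwasawa theory*, J. Algebraic Geom. 19 (2010).
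- [DD] T. Dokchitser, V. Dokchitser, *Root numbers and parity of ranks of elliptic curves*, J. reine angew. Math. 658 (2011).
- [DGKM] V. Dokchitser, H. Green, A. Konstantinou, A. Morgan, *Parity of ranks of Jacobians of curves*, arXiv:2211.06357.
- [dJ] A. J. de Jong, *The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure*, J. Algebraic Geom. 2 (1993).
- [DM] V. Dokchitser, C. Maistret, *On the parity conjecture for abelian surfaces*, Proc. London Math. Soc. 127 (2023); arXiv:1911.04626.
- [Do] J. Docking, *$2^\infty$-Selmer rank parities via the Prym construction*, arXiv:2108.09564.
- [DP] P. Deligne, G. Pappas, *Singularités des espaces de modules de Hilbert, en les caractéristiques divisant le discriminant*, Compositio Math. 90 (1994).
- [Fa] G. Faltings, *Explicit resolution of local singularities of moduli-spaces*, J. reine angew. Math. 483 (1997).
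- [FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.
- [Fl] M. Flach, *A generalisation of the Cassels–Tate pairing*, J. reine angew. Math. 412 (1990).
- [GM] H. Green, C. Maistret, *The 2-parity conjecture for elliptic curves with isomorphic 2-torsion*, arXiv:2110.06718.
- [Ko] A. Konstantinou, *Brauer relations, isogenies and parities of ranks*, arXiv:2311.02137.
- [Mo] A. Morgan, *2-Selmer parity for hyperelliptic curves in quadratic extensions*, Proc. London Math. Soc. 127 (2023); arXiv:1504.01960.
- [NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of number fields*, 2nd ed., Springer, 2008.
- [PR] B. Poonen, E. Rains, *Self cup products and the theta characteristic torsor*, Math. Res. Lett. 18 (2011).
- [PS] B. Poonen, M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).
- [Sa] M. Sabitova, *Root numbers of abelian varieties*, Trans. Amer. Math. Soc. 359 (2007).
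- [Sc] E. Schaefer, *Class groups and Selmer groups*, J. Number Theory 56 (1996).
- [Yu] C.-F. Yu, *Irreducibility of the Siegel moduli spaces with parahoric level structure*, Int. Math. Res. Not. (2004); arXiv:math/0402375.
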